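\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\ee}{\mathbf e}
\newcommand{\V}{\mathscr V}
\newcommand{\MM}{\mathscr M}
\newcommand{\RR}{\mathscr R}
\newcommand{\FF}{\mathscr F}
\newcommand{\GG}{\mathscr G}
\newcommand{\p}{\mathfrak p}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fr}{\operatorname{Fr}}

\begin{document}
\title[Rates of convergence for Selmer groups]{Rates of convergence for $\ell^\infty$-Selmer groups in degree $\ell$ twist families}
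\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smith determined the distribution of $\ell^\infty$-Selmer groups among the twists of height at most $H$ of a Galois module over a number field, with error $\exp(-c\sqrt{\log\log\log H})$. Under the same hypotheses, we show that the error is either $O((\log H)^{-c})$ or of exact order $(\log\log H)^{-1/2}$, and we give an algebraic criterion that decides between the two. We also prove that the Selmer groups of unrelated modules of the first kind are independent.
\end{abstract}
\maketitle

\section{Introduction}

Let $N$ be a divisible Galois module over a number field $F$, with an automorphism of $\ell$-power order. Under explicit hypotheses on $N$, Smith \cite{Smi1,Smi2} proved that the $\ell^\infty$-Selmer groups of the favored twists of $N$ follow a random matrix law. Write $D(H)$ for the total variation distance between that law and the distribution among twists of height at most $H$. His main theorem \cite[Theorem 2.14]{Smi2} is
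\[D(H)\le \exp\big(-c(\log\log\log H)^{1/2}\big).\]

We improve this for every module and number field to which it applies. The answer depends on whether $N$ is \emph{critical}, meaning that one of its nontrivial Tamagawa ratios has logarithm of mean zero. Theorem \ref{thm:main} states that
\[D(H)\ll(\log H)^{-c}\ \text{ if $N$ is not critical},\qquad D(H)\asymp(\log\log H)^{-1/2}\ \text{ if it is.}\]
The second estimate is sharp. The first cannot be improved in general except in the value of $c$, by Proposition \ref{prop:congruent}. We do not determine the best $c$, and we do not weaken the hypotheses on an individual module. We can, however, treat several modules at once. Here is one application.

\begin{thm}\label{thm:jac}
Take polynomials $f_1,\dots,f_n$ of odd degrees at least $3$ over a number field $F$, with full symmetric Galois groups and distinct splitting fields. Let $A_i$ be the Jacobian of $y^2=f_i(x)$. Choose $\chi$ uniformly among the quadratic characters of $G_F$ of height at most $H$ with prescribed restrictions at the places over $2\infty$ and the places of bad reduction.

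Then the joint distribution of the groups $\Sel^{2^\infty}A_i^\chi$ is within $O((\log H)^{-c})$, in total variation, of a product of the alternating laws of Section \ref{sec:results}. In particular, outside a proportion $O((\log H)^{-c})$ of characters, every $A_i^\chi$ has rank at most $1$.
\end{thm}

For moments of the lowest Selmer group, savings of a power of $\log H$ go back to Heath-Brown \cite{HB1,HB2} and Fouvry--Kl\"uners \cite{FK}. Keliher and Park \cite{KP} study convergence for that layer under the extended Riemann hypothesis. Smith \cite{Smi3} has found the limiting distribution of $2^\infty$-Selmer coranks for every elliptic curve over $\Q$. The closest work on higher layers is over function fields. There Shen \cite{Shen}, extending work of Koymans, Pagano and Shusterman, uses $2$-adic lifting to bound the proportion of quadratic $L$-functions with a central zero by a negative power of the conductor degree. This is the analogue of a power of $\log H$.

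\subsection{Our method}
We take from Smith the use of grids of twists, the idea of differencing the Cassels--Tate pairing over cubes in a grid, and the moment estimates of \cite[Sections 5--7]{Smi2}. We do not use the main theorem of \cite{Smi1}.

At level $k$, we parameterize cocycles by their values on the generators of a free group. The conditions that fix the lower levels then have vanishing $(k+2)$-fold differences, so the Cauchy--Schwarz inequality removes them. Free groups and differences are used in a closely related way, for modules of rank one, in \cite[Sections 8--9]{Shen}. The expansion behind this step is Fox's free differential calculus.

Both \cite{Smi1} and \cite{Shen} take differences at primes where the Selmer classes being tested are unramified. To save a power of $\log H$ in total variation, we must test about $\sqrt{\log\log H}$ classes together, and then such primes usually do not exist. At other primes, differencing creates extra terms governed by fields too large for the Chebotarev theorem. Our main device is a second moment over the ramification of the dual classes, in which these terms cancel. What remains is controlled by a field of degree $e^{O(k)}$, which lets $k$ be as large as $c\log\log H$.

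\subsection{An overview of this paper}
Section \ref{sec:results} states the results and Section \ref{sec:examples} gives examples. Section \ref{sec:grids} constructs the grids. Section \ref{sec:fixed} treats the lowest Selmer group on a grid, and Section \ref{sec:CT} treats the Cassels--Tate pairings. The main theorems are proved in Section \ref{sec:final}.

\section{Main results}\label{sec:results}

We use the definitions of \cite[Section 2]{Smi2}, which we now recall.

\begin{notat}
Fix a power $q$ of a prime $\ell$ and a primitive $q$th root of unity $\xi$, and put $\omega=\xi-1$. A \emph{twistable module} $N$ is a nonzero discrete $\Z_\ell[\xi][G_F]$-module whose underlying group is a finite power of $\Q_\ell/\Z_\ell$. It is unramified outside a finite set $\V_0$ containing the places over $\ell\infty$. Its dual is $N^\vee$.

A character $\chi\colon G_F\to\langle\xi\rangle$ gives a twist $N^\chi$, with $N^\chi[\omega]=N[\omega]$. The local condition in $H^1(G_v,N^\chi)$ is a chosen divisible submodule $W_v(\chi|_{G_v})$ for $v\in\V_0$. At other places it is $0$ if $\chi$ ramifies, and is the unramified subgroup otherwise. The preimages of these conditions define $\Sel^{\omega^k}N^\chi\subseteq H^1(G_F,N^\chi[\omega^k])$. Put
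\[V_k(N^\chi)=\omega^{k-1}\Sel^{\omega^k}N^\chi\subseteq H^1(G_F,N[\omega]).\]
This contains the \emph{torsion classes}, the image of $H^0(G_F,N[\omega])$ under the connecting map for $N^\chi[\omega^2]$. Its dimension modulo these classes is $r_{\omega^k}(N^\chi)$.

We only consider \emph{admissible} $\chi$: outside $\V_0$, each inertia group has trivial image or full image in $\langle\xi\rangle$. The \emph{height} of $\chi$ is the norm of the product $\mathfrak h(\chi)$ of its ramified primes outside $\V_0$. We fix the restrictions $(\chi_v)_{v\in\V_0}$ of some global character, and write $\mathbb X(H)$ for the set of admissible $\chi$ of height at most $H$ with these restrictions.
\end{notat}

\begin{defn}
For a $G_F$-submodule $T\subseteq N[\omega]$ and $\sigma\in G_{F(\mu_q)}$, put
\[f_T(\sigma)=\dim N[\omega]^\sigma-\dim(N/T)[\omega]^\sigma.\]
We call $T$ \emph{cofavored} if $f_T=0$. A twist is \emph{favored} if $\sum_{\p\mid\mathfrak h(\chi)}f_T(\Fr_\p)\ge0$ for all $T$, and $N$ is \emph{potentially favored} if the favored twists have positive density. In that case every $f_T$ has nonnegative mean \cite[Definition 4.1, Proposition 8.11]{Smi2}. We call $N$ \emph{critical} if $f_T$ has mean zero for some $T\ne0,N[\omega]$.

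The \emph{connecting maps} are the maps $\delta_\sigma\colon N[\omega]^\sigma\to N[\omega]_\sigma$ given by $N[\omega^2]$, for $\sigma\in G_{F(\mu_q)}$. A class in $H^1(G_F,N[\omega])$ is \emph{universal} if it obeys the local conditions at $\V_0$ and is trivial on $\langle\sigma\rangle$ for all these $\sigma$. Two modules are \emph{related} if some equivariant isomorphism of their $\omega$-torsion commutes with the connecting maps.
\end{defn}

The following are the hypotheses of \cite[Theorem 2.14]{Smi2}.

\begin{ass}\label{ass}
The module $N$ is potentially favored, and its only cofavored submodules are $0$ and $N[\omega]$. The only equivariant automorphisms of $N[\omega]$ commuting with the connecting maps are scalars. Neither $N$ nor $N^\vee$ has a nonzero universal class. Finally, one of the following holds.
\begin{itemize}
\item \emph{Non-self-dual case}: $N$ and $N^\vee$ are unrelated.
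\item \emph{Alternating case}: $q=2$ and $N$ has alternating structure. In particular, an alternating pairing identifies $N$ with $N^\vee$, and the local conditions are self-dual.
\end{itemize}
\end{ass}

\begin{lem}\label{lem:parity}
In the alternating case, the Cassels--Tate pairing on $\Sel N^\chi$ is alternating, and the parity of $r_\omega(N^\chi)$ is the same for all $\chi\in\mathbb X(H)$ of height greater than $1$.
\end{lem}
\begin{proof}
Let $\psi_0\in H^1(G_F,N[2])$ be the class of the torsor of quadratic refinements of the pairing on $N[2]$. If $\mathsf q$ is a refinement, then $\mathsf q\circ\sigma-\mathsf q$ is linear and vanishes on $N[2]^\sigma$. It therefore equals $\lambda\circ\sigma-\lambda$ for some linear $\lambda$, so $\psi_0$ is trivial on $\langle\sigma\rangle$. The identity $\phi\cup\phi=\phi\cup\psi_0$ of \cite{PR} shows that $\psi_0$ lies in every self-dual local condition. So $\psi_0$ is universal, and hence zero.

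The first claim now follows from \cite[Theorem 1.7]{MS}. Since $G_F$ fixes a refinement, the map $\sigma\mapsto\dim N[2]^\sigma\bmod 2$ is the Dickson homomorphism. The second claim then follows from \cite[Section 10.1]{Smi2}.
\end{proof}

In the non-self-dual case, $u=r_\omega(N^\chi)-r_\omega((N^\vee)^\chi)$ is constant on the same twists \cite[Remark 2.11]{Smi2}. Let $P(j\,|\,n)$ be the probability that a uniform $(n-u)\times n$ matrix over $\F_\ell$ has kernel of dimension $j$. In the alternating case, use a uniform alternating $n\times n$ matrix over $\F_2$. Let $P(j\,|\,\infty)$ be the limit in $n$, taken along the parity of Lemma \ref{lem:parity} in the alternating case. For a nonincreasing sequence $\mathbf r=(r_1,r_2,\dots)$, put
\[P_N(\mathbf r)=P(r_1\,|\,\infty)\prod_{k\ge1}P(r_{k+1}\,|\,r_k).\]
Write $\mathbf r(N^\chi)=(r_{\omega^k}(N^\chi))_{k\ge1}$.

\begin{thm}\label{thm:main}
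Suppose $N$ satisfies Assumption \ref{ass}. Choose $\chi$ uniformly among the favored twists in $\mathbb X(H)$, and put
\[D(H)=\sum_{\mathbf r}\big|\Pr(\mathbf r(N^\chi)=\mathbf r)-P_N(\mathbf r)\big|.\]
There are $c,C>0$, depending only on $N$, $F$ and $\V_0$, such that the following hold for $H>C$.
\begin{enumerate}
\item If $N$ is not critical, then $D(H)\le(\log H)^{-c}$.
\item If $N$ is critical, then $c(\log\log H)^{-1/2}\le D(H)\le C(\log\log H)^{-1/2}$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:joint}
Let $N_1,\dots,N_n$ be noncritical modules satisfying Assumption \ref{ass} for the same $q$, $\V_0$ and $(\chi_v)_v$. Suppose $N_i$ is related to neither $N_j$ nor $N_j^\vee$ for $i\ne j$. Then there is $c>0$ such that, for $\chi$ uniform in $\mathbb X(H)$,
\[\sum_{\mathbf r_1,\dots,\mathbf r_n}\Big|\Pr\big(\mathbf r(N_i^\chi)=\mathbf r_i\text{ for all }i\big)-\prod_iP_{N_i}(\mathbf r_i)\Big|\ll(\log H)^{-c}.\]
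\end{thm}

From now on $H$ is large, $L=\log\log H$, and $\ee(a)=\exp(2\pi ia)$. Positive constants $c,C$ depend on the fixed data and may change from line to line. A quantity is \emph{negligible} if it is $O(\exp(-(\log H)^c))$. It stays negligible when multiplied by $\exp(L^C)$.

\section{Examples}\label{sec:examples}

\begin{ex}
If $N[\omega]$ is irreducible, then $N$ is not critical and every twist is favored. This covers the module used for class groups in \cite[Example 3.11]{Smi2}. It also covers the modules $A_i[2^\infty]$ of Theorem \ref{thm:jac}, which satisfy Assumption \ref{ass} by \cite[Examples 3.3 and 3.7]{Smi2}. Their $2$-torsion fields are distinct, so Theorem \ref{thm:jac} follows from Theorem \ref{thm:joint}.
\end{ex}

\begin{ex}
Take the curve $y^2=x(x^2+ax+b)$, where none of $b$, $a^2-4b$ and $b(a^2-4b)$ is a square in $F$. Its $2$-power torsion satisfies Assumption \ref{ass} by \cite[Example 3.4]{Smi2}. If $T$ is generated by $(0,0)$, both terms of $f_T$ have mean $3/2$. So this module is critical.
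\end{ex}

The $2$-power torsion of $y^2=x^3-x$ over $\Q$ satisfies Assumption \ref{ass} by \cite[Example 3.1]{Smi2}. Here each $f_T$ is nonnegative, so all twists are favored and the module is not critical.

\begin{prop}\label{prop:congruent}
For this module, with $\V_0=\{2,\infty\}$ and trivial $\chi_v$, we have $D(H)\gg(\log H)^{-3/2}$.
\end{prop}
\begin{proof}
Put $n=\lceil\sqrt L\rceil$. If $p_1,\dots,p_n\equiv1\bmod8$ are primes that are squares modulo one another, then the twist by their product has $r_2=2n$, by Monsky's appendix to \cite{HB2}.

For $i<n$, let $p_i$ range over a dyadic interval on which $i<\log\log p_i-L/2<i+1$. Let $p_n$ range over $(Z/2,Z]$, where $Z$ is $H$ divided by the product of the other right endpoints. Together these boxes contain at least $e^{-Cn}H/\log H$ tuples of primes that are $1$ mod $8$. On each box, every nontrivial product of the symbols $(p_i/p_j)$ with $i<j$ has negligible mean, by the bilinear estimate \cite[Lemma 4]{HB1}. Hence
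\[\Pr(r_2=2n)\ge 2^{-n^2/2-Cn}/\log H=(\log H)^{-1-\frac12\log2+o(1)}.\]
The predicted probability is $2^{-2n^2+O(n)}=(\log H)^{-2\log2+o(1)}$. Since $1+\frac12\log2<2\log2<\frac32$, the result follows.
\end{proof}

\section{Gridding}\label{sec:grids}

\subsection{The fixed data}
Choose $\V\supseteq\V_0$ and $K/F$ so that $(K/F,\V)$ unpacks $N$ and $N^\vee$ in the sense of \cite{Smi1}. This is the standing hypothesis of \cite[Sections 5--9]{Smi2}. We take $\V$ so large that
\begin{equation}\label{eq:sha}
\text{no nonzero class in $H^1(G_F,N^\vee[\omega])$ is trivial at $\V$ and unramified elsewhere.}
\end{equation}
This is possible because only finitely many classes are unramified outside $\V_0$, and a class that is trivial at all places is universal.

Write $K_1$ for the field $K(\V)$ of \cite{Smi2}, and put $G_1=\Gal(K_1/F(\mu_q))$. The extension $K_1/F$ is finite, Galois and unramified outside $\V$. It splits $N[\omega^2]$, $N^\vee[\omega^2]$, and all classes in $H^1(G_F,(N\oplus N^\vee)[\omega])$ that are unramified outside $\V$.

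Fixing the restrictions of $\chi$ at $\V$ divides our family into boundedly many pieces, each of which satisfies Assumption \ref{ass}. We work on one piece and redefine $\mathfrak h(\chi)$ using $\V$. This changes $H$ by a constant factor. We keep the original meaning of \emph{favored}, which now reads $\sum_{\p\mid\mathfrak h(\chi)}f_T(\Fr_\p)\ge b_T$ for certain constants $b_T$.

In this section, probabilities refer to all twists admissible for $\V$ of height at most $H$. There are $\asymp H(\log H)^{\kappa-1}$ of these, where $\kappa=\varphi(q)/[F(\mu_q):F]$, and the family of Theorem \ref{thm:main} has comparable size \cite[Propositions 8.1, 8.10 and 8.11]{Smi2}.

\subsection{Good grids}
Put $Z(\beta)=\exp((\log H)^\beta)$. Choose a large constant $C_1\ge11$, then a sufficiently small $\theta>0$, and put $\theta'=C_1\theta$. Define $\alpha>1$ by $\log\alpha=\exp(-\exp((11\theta L)^{3/4}))$. We use the intervals
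\[[Z(11\theta)\alpha^i,\ Z(11\theta)\alpha^{i+1}),\qquad i\in\Z,\]
whose left endpoints are at least $Z(\theta/2)$. Primes of smaller norm are \emph{tiny}. For $i\ge0$, these are exactly the intervals of \cite[Notation 8.2]{Smi2} for the height $H'>H$ defined by $\log\log H'=(11\theta L)^3$.

A \emph{cell} is the set of ideals $\mathfrak h(\chi)$ with given tiny prime factors and with their other prime factors lying one in each of a given set of intervals. We require all these ideals to have norm at most $H$. Index the prime factors by a set $S$.

We divide the twists over a cell into grids as in \cite[Definition 9.1]{Smi2}. A grid has the form $X=\prod_{s\in S}X_s$, with twists
\[\chi(x)=\chi_0\prod_s\chi_{x_s}.\]
Here $\chi_0$ is unramified outside $\V$, and each index has a \emph{type} $(\sigma_s,\gamma_s)\in G_1\times(\Z/q\Z)^\times$. For a tiny index, $X_s$ is a single prime of $\overline\Q$. Otherwise, $X_s$ contains one prime of $\overline\Q$ over each prime of $K_1$ that lies over the $s$th interval and has Frobenius in the class of $\sigma_s$. Outside $\V$, the character $\chi_{x_s}$ ramifies only at $x_s\cap F$. Its restrictions at $\V$ depend only on the type of $s$.

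A uniform twist over the cell is obtained by choosing $\chi_0$ and the types independently, and then choosing $x\in X$ uniformly; see the proofs of \cite[Propositions 8.11 and 9.2]{Smi2}. By the Chebotarev theorem for $K_1/F$, the types of the nontiny indices are uniformly distributed up to a negligible error.

Let $S_{\rm sm}$ consist of the indices whose primes have norm less than $Z(11\theta)$. Let $S_{\rm lg}$ consist of those whose intervals lie above $Z(10\theta')$, and let $S_{\rm med}$ be the rest. Among the nontiny indices with $\sigma_s=1$, let $A$ consist of those whose intervals lie below $Z(\theta)$, and let $B$ consist of those whose intervals lie in $[Z(10\theta),Z(11\theta))$. Finally, put
\[t=t(X)=\min\Big(L,\ \min_{T\ne0,N[\omega]}\sum_{s\in S}f_T(\sigma_s)\Big).\]
A grid is \emph{favored} if its twists are favored and have the required restrictions at $\V$. Such a grid has $t\ge-C$.

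For $\beta\in\{\theta,\theta'\}$, call a quadratic field \emph{$\beta$-exceptional} if its discriminant has magnitude at most $Z(3\beta)$ and its zeta function vanishes somewhere in $(1-(\log H)^{-4\beta},1)$. By the Landau--Page theorem there is at most one such field, and its discriminant has magnitude $\gg(\log H)^{4\beta}$. Let $\widetilde K$ be the normal closure of $K_1$ over $\Q$.

\begin{defn}
A grid is \emph{good} if the following hold.
\begin{enumerate}
\item We have $|A|,|B|\ge cL$, $|S|\le2\kappa L$, and $|S_{\rm sm}|\le22\kappa\theta L$.
\item Each $\sigma\in G_1$ equals $\sigma_s$ for at least $|S|/(2|G_1|)$ indices $s\in S_{\rm lg}$, and $|S_{\rm sm}\cup S_{\rm med}|\le|S|/(8|G_1|)$.
\item Each exceptional field ramifies at some prime that is unramified in $\widetilde K$ and lies below no member of $\V\cup\bigcup_{s\in S_{\rm sm}}X_s$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:good}
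A random twist comes from a good grid with probability $1-O(e^{-cL})$. For fixed $c_0>0$, the mean of $e^{-c_0t}\mathbf 1_{X\text{ good and favored}}$ is $O(L^{-1/2})$. It is $O(e^{-cL})$ if $N$ is not critical.
\end{prop}
\begin{proof}
Each ideal $\mathfrak h$ with $n$ prime factors carries a fixed multiple of $\varphi(q)^n$ twists. For bounded weights $z(\p)\ge0$, the standard bound for nonnegative multiplicative functions \cite[Theorem 01]{HT} gives
\begin{equation}\label{eq:HR}
\EE\prod_{\p\mid\mathfrak h(\chi)}z(\p)\ll\exp\Big(\varphi(q)\sum_{\mathrm N\p\le H}\frac{z(\p)-1}{\mathrm N\p}\Big),
\end{equation}
where $\p$ runs over the primes that split in $F(\mu_q)$. Take $z$ to be a constant near $1$ on one of the ranges of primes above, and $1$ elsewhere. Markov's inequality shows that, outside probability $O(e^{-cL})$, the number of prime factors in the range is within any fixed relative error of $\varphi(q)\sum1/\mathrm N\p$.

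An ideal with $O(L)$ prime factors that lies in no cell either has two factors in one interval or has norm at least $H\alpha^{-CL}$. There are $O(HL\log\alpha+H^{1-c})$ such ideals. Their weights are $(\log H)^{O(1)}$, so we may discard them. Hoeffding's inequality for the types now gives (1) and (2), provided $\theta'$ is small.

For (3), let $d$ be the product of the primes that ramify in a $\beta$-exceptional field, are unramified in $\widetilde K$, and do not lie below $\V$. An ideal $\mathfrak a$ of norm at most $\sqrt H$ with $n$ prime factors divides $\mathfrak h(\chi)$ with probability $O(\varphi(q)^n/\mathrm N\mathfrak a)$. Suppose $d$ has a prime factor $p>\log H$. If (3) fails, then $\chi$ ramifies at a prime of norm below $Z(11\theta)$ that lies over $p$ or shares an interval with a prime over $p$. This has probability $O(1/\log H)$. If $d$ has no such factor, the primes over $d$ are tiny, and (3) fails only if $d$ divides the height. This has probability $O(d^{-1/2})$.

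If $f_T$ has positive mean, \eqref{eq:HR} with $z=e^{-\epsilon f_T}$ shows that $\sum_sf_T(\sigma_s)\ge cL$ outside probability $O(e^{-cL})$. If $f_T$ has mean zero and $T\ne0,N[\omega]$, then $f_T$ is not constant. In a cell with $\asymp L$ nontiny indices, the sum then takes any given value with probability $O(L^{-1/2})$. Summing over $T$ and over values at least $-C$ gives the last claims.
\end{proof}

\begin{lem}\label{lem:cheb}
Fix a good grid and $\beta\in\{\theta,\theta'\}$. Let $E'\supseteq K_1$ lie in a finite Galois $\ell$-extension of $K_1$, with $[E':\Q]\le(\log H)^\beta$. Suppose $E'/F$ ramifies only at $\V$ and at $O(L)$ primes of norm at most $Z(\beta)$ lying below $\bigcup_{s\in S_{\rm sm}}X_s$. If $E'/E$ is Galois, then the Chebotarev theorem for $E'/E$ holds up to any $Z\ge Z(10\beta)$ with error $O(Z\exp(-(\log H)^\beta))$.
\end{lem}
\begin{proof}
The absolute discriminant $\Delta$ of $E'\widetilde K$ satisfies $\log\Delta=o((\log H)^{3\beta})$, and this field is reached from $\Q$ by a tower of normal extensions. By \cite[Lemma 10]{Stark}, any zero of its zeta function in $[1-(16\log\Delta)^{-1},1)$ comes from a quadratic subfield. Condition (3) therefore excludes zeros in $(1-(\log H)^{-4\beta},1)$. The same holds for $\zeta_{E'}$, which divides $\zeta_{E'\widetilde K}$ by the Aramata--Brauer theorem.

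Put $n=[E':\Q]$. Since $\log Z\ge10n(\log\Delta)^2$, the theorem of Lagarias and Odlyzko \cite[Theorem 8.6]{Smi2} applies. It gives an error $\ll Z^{1-(\log H)^{-4\beta}}+nZ\exp(-c\sqrt{\log Z/n})$.
\end{proof}

\section{Fixed point Selmer groups in good grids}\label{sec:fixed}

Fix a good favored grid. Write $x=(y,z)$, where $y$ consists of the coordinates in $S_{\rm sm}$. In this section $y$ is fixed, expectations are over $z$, and all estimates are uniform in $y$.

\subsection{Smith's moment estimates}
Let $M$ be a twistable module of corank $g\le L$ unpacked by $(K/F,\V)$. We recall the setup of \cite[Sections 5--6]{Smi2}.

The classes in $H^1(G_F,M[\omega])$ unramified outside $\V$ and $x$ are parameterized by a space $\MM$ that does not depend on $x$. Its elements are tuples $m=(\phi_0,(n_s)_s)$. Here $\phi_0$ is a class unramified outside $\V$, and $n_s\in M[\omega]^{\sigma_s}$ is the value at a tame generator at $x_s$ on which $\chi(x)$ equals $\xi$. The conditions at $\V$ define a subspace $\MM_0$ of index at most $e^{Cg}$.

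The condition at $x_s$ is the vanishing of a linear map $a_{s,x}\colon\MM\to M[\omega]_{\sigma_s}$. If $\phi_0=0$ and every $n_{s'}$ lies in a submodule $T$, then $a_{s,x}(m)\equiv-\delta_{\sigma_s}(n_s)$ modulo the image of $T$. Identify $\mu_\ell$ with $\frac1\ell\Z/\Z$, and put
\[\RR=\bigoplus_s(M[\omega]^\vee)^{\sigma_s},\qquad\langle r,m\rangle_x=\sum_s\gamma_sr_s(a_{s,x}(m)).\]
Then $\#\MM\le e^{Cg}\#\RR$, and for $m\in\MM_0$,
\begin{equation}\label{eq:fourier}
\Pr(m\text{ is Selmer})=\frac1{\#\RR}\sum_{r\in\RR}\EE_z\,\ee(\langle r,m\rangle_x).
\end{equation}

Let $Q(m)$ be the span of the elements $\tau n_s-\tau'n_{s'}$ with $\tau,\tau'\in G_F$. Consider those $s\in S_{\rm lg}$ for which $n_s$ is an affine combination of the values on each of two disjoint subsets of $S_{\rm lg}\setminus\{s\}$. If these indices alone give a smaller span than $Q(m)$, then $m$ is \emph{borderline}. We call $m$ \emph{generic} if it is not borderline and $Q(m)=M[\omega]$. Genericity depends only on $(n_s)_{s\in S_{\rm lg}}$.

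A pair $(r,m)$ is \emph{ignorable} if $(\tau r_s-r_{s'})(\tau n_s-n_{s'})\ne0$ for some $\tau\in G_F$ and some $s\ne s'$ in one of two situations:
\begin{enumerate}
\item[(i)] neither index is in $S_{\rm sm}$;
\item[(ii)] $s\in S_{\rm lg}$, $s'\in S_{\rm sm}$, and $(\tau'r_s-r_s)(\tau'n_s-n_s)=0$ for all $\tau'\in G_F$.
\end{enumerate}

\begin{lem}\label{lem:ign}
For ignorable pairs, $\EE_z\,\ee(\langle r,m\rangle_x)$ is negligible.
\end{lem}
\begin{proof}
With $y$ fixed, our grid is a refinement of a grid of height $H'$ in the sense of \cite{Smi2}. The first assertion of \cite[Proposition 9.3]{Smi2} holds for all such grids. It bounds the mean by $Z(11\theta)^{-c}$ in situation (i).

For the remaining pairs, fix all coordinates except $x_s$. Let $E'$ be the maximal abelian extension of $K_1$ of exponent dividing $q$ that is unramified outside $\V$ and the primes of $F$ below $y$. As in the second half of the proof just cited, \cite[Proposition 5.4]{Smi2} and \cite[Proposition 3.23]{Smi1} bound the mean by the error in equidistribution of Frobenius in $\Gal(E'/F)$ over the $s$th interval. The degree of $E'$ is at most $C^{1+|S_{\rm sm}|}$, with $C$ independent of $\theta$. This is at most $(\log H)^{\theta'}$ if $C_1$ is large, so Lemma \ref{lem:cheb} applies.
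\end{proof}

We can now state the results we take from \cite{Smi2}. They hold for any partition of $S$. We have substituted condition (2) of a good grid and Lemma \ref{lem:ign} into their error terms.

\begin{thm}[Smith]\label{thm:smith}
For a submodule $Q\subseteq M[\omega]$, put $\mathcal T(Q)=\ell^{-\sum_sf_Q(\sigma_s)}$. The following hold, with the expectations taken up to negligible errors.
\begin{enumerate}
\item[(a)] \cite[Propositions 6.11, 6.12]{Smi2} The expected number of nonborderline Selmer elements with $Q(m)=Q$ is at most $e^{Cg^2}\mathcal T(Q)$. For borderline elements it is at most $e^{Cg^2-cL}\mathcal T(Q)$.
\item[(b)] \cite[Proposition 6.6]{Smi2} Suppose $m$ is not borderline, $Q=Q(m)$, and $(r,m)$ is not ignorable. Then there is an alternating equivariant map $\Gamma\colon Q\to Q^\vee$ with $(\tau r_s-\tau'r_{s'})|_Q=\Gamma(\tau n_s-\tau'n_{s'})$ for all $s,s',\tau,\tau'$.
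\item[(c)] \cite[Proposition 7.3]{Smi2} Suppose $\Gamma\colon M[\omega]\to M[\omega]^\vee$ is alternating and equivariant, and does not commute with the connecting maps. Then the bilinear form attached to the quadratic form $m\mapsto\langle(\Gamma n_s)_s,m\rangle_x$ on $\{\phi_0=0\}$ has rank at least $cL$.
\item[(d)] \cite[Proposition 7.7]{Smi2} Suppose $M=N^{\oplus h}$ and $Q=W\otimes N[\omega]$, with $W\subseteq\F_\ell^h$ of dimension $j$. Then the expected number of Selmer elements with $Q(m)=Q$ is
\[(\#H^0(G_F,N[\omega]))^h\,\ell^{b(j)}+O(e^{Cg^2-cL}).\]
Here $b(j)=ju$ in the non-self-dual case and $b(j)=j(j+1)/2$ in the alternating case.
\end{enumerate}
\end{thm}

As in its application in \cite[Proposition 10.3]{Smi2}, part (d) uses Assumption \ref{ass} only for the local twists occurring on the grid.

By (b), the unignorable $r$ for a generic $m$ are exactly those of the form
\begin{equation}\label{eq:unign}
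r_s=\Gamma n_s+r_0,
\end{equation}
with $\Gamma$ alternating and equivariant and $r_0$ invariant under $G_F$. So \eqref{eq:fourier} gives
\begin{equation}\label{eq:spread}
\Pr(m\text{ is Selmer})\le e^{Cg^2}/\#\MM\qquad\text{for generic }m.
\end{equation}

\subsection{From moments to ranks}
In the alternating case, we regard copies of $N^\vee$ as copies of $N$.

\begin{lem}\label{lem:regular}
Let $M$ be a direct sum of copies of $N$ and $N^\vee$. Call $m$ \emph{irregular} if it is borderline or $Q(m)$ is not cofavored. The expected number of irregular Selmer elements is at most $e^{Cg^2-ct}$. Any other Selmer element is generic if and only if, for each of $N$ and $N^\vee$, its components in that module are independent modulo torsion classes.
\end{lem}
\begin{proof}
The dual of $(N/T)[\omega]$ is $(N^\vee/T^\perp)[\omega]$, so $f_{T^\perp}=f_T$. Transposition preserves the property of commuting with connecting maps. Thus \cite[Proposition 4.7]{Smi2} applies, and the cofavored submodules of $M[\omega]$ are those of the form $W\otimes N[\omega]\oplus W'\otimes N^\vee[\omega]$. These have $\mathcal T(Q)=1$.

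Filter $M$ by its summands, and let $Q_i$ be the graded pieces of a submodule $Q$. Left exactness of invariants gives $f_Q\ge\sum_if_{Q_i}$ pointwise. If some $Q_i$ is proper and nonzero, then $\sum_sf_Q(\sigma_s)\ge t-Cg$. Otherwise $f_Q\ge0$, and the sum is at least $cL$ unless $Q$ is cofavored. There are at most $e^{Cg^2}$ submodules, so Theorem \ref{thm:smith}(a) gives the first claim.

If $Q(m)$ is cofavored, it is proper exactly when some nontrivial combination $\phi$ of the components in $N$, or of those in $N^\vee$, has $Q(\phi)=0$. Torsion classes have this property. Conversely, if $Q(\phi)=0$, we can subtract a torsion class to make $\phi$ unramified at each $x_s$. The local condition then makes it trivial there. Since the $\sigma_s$ cover $G_1$, it is universal, and hence zero.
\end{proof}

\begin{prop}\label{prop:base}
Put $\nu_X(j)=\Pr(r_\omega(N^{\chi(x)})=j)-P(j\,|\,\infty)$. Then
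\[\sum_j|\nu_X(j)|\ll e^{-ct}\qquad\text{and}\qquad\sum_j\ell^{4j}|\nu_X(j)|\ll1.\]
\end{prop}
\begin{proof}
By \cite[Proposition 10.4]{Smi2}, the predicted $h$th moment of $\ell^{r_\omega}$ is $\sum_{W\subseteq\F_\ell^h}\ell^{b(\dim W)}$. Lemma \ref{lem:regular} and Theorem \ref{thm:smith}(d) therefore give
\begin{equation}\label{eq:moments}
\Big|\sum_j\ell^{hj}\nu_X(j)\Big|\le e^{Ch^2-ct}\qquad(1\le h\le\sqrt L).
\end{equation}
This proves the second claim. For the first, we may assume $t$ is large.

Put $h=\lfloor\epsilon\sqrt t\rfloor$ with $\epsilon$ small. Let $\beta$ be $1$ in the non-self-dual case and $2$ in the alternating case. Under both distributions, the $h$th moment is at most $\ell^{\beta h^2/4+O(h)}$. Let $\Omega$ be the set of the $h+1$ smallest possible ranks, which are spaced by $\beta$. For $j\in\Omega$, put
\[p_j(Y)=\prod_{i\in\Omega\setminus\{j\}}\frac{Y-\ell^i}{\ell^j-\ell^i}.\]
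The coefficients of $p_j$ are bounded by $e^{Ch^2}$. Since $|\ell^j-\ell^i|\ge\ell^i/2$, every possible rank $r$ satisfies
\begin{equation}\label{eq:interp}
|p_j(\ell^r)-\mathbf 1_{r=j}|+\mathbf 1_{r\notin\Omega}\le\ell^{hr-\beta h^2/2+O(h)}.
\end{equation}
Taking expectations under both distributions gives $\sum_j|\nu_X(j)|\le e^{Ch^2-ct}+\ell^{-h^2/4+O(h)}$.
\end{proof}

\section{The Cassels--Tate pairing in good grids}\label{sec:CT}

Take $M=N^{\oplus h}$ and $\chi=\chi(x)$. By \cite[Theorem 1.3]{MS}, the sequence
\[0\to M[\omega]\to M^\chi[\omega^{k+1}]\xrightarrow{\ \omega\ }M^\chi[\omega^k]\to0\]
gives a pairing $\langle\ ,\ \rangle_k$ on $V_k(M^\chi)\times V_k((M^\vee)^\chi)$ whose kernels are the two spaces $V_{k+1}$. It is the sum of the pairings for the $h$ copies of $N$.

An $\omega^k$-Selmer cocycle lifts locally everywhere. By \eqref{eq:sha} and Poitou--Tate duality, it equals $\omega\widetilde\phi$ for a global cocycle $\widetilde\phi$ unramified outside $\V$ and $x$. Then \cite[Definition 3.2]{MS} reads
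\begin{equation}\label{eq:CT}
\langle\omega^k\widetilde\phi,\psi\rangle_k=\sum_v\operatorname{inv}_v\big((\widetilde\phi_v-\phi'_v)\cup\psi_v\big),
\end{equation}
where $\phi'_v$ is any local cocycle in the local conditions with $\omega\phi_v'=\omega\widetilde\phi_v$. Only the places in $\V$ and those below $x$ contribute.

Fix $\epsilon_0>0$ so small that $k\le\epsilon_0L$ implies
\begin{equation}\label{eq:k}
k+1\le|A|,\qquad2^{k+2}\le(\log H)^{\theta/8},\qquad q^{2k+4}[K_1:\Q]\le(\log H)^\theta.
\end{equation}
Take $1\le k\le\epsilon_0L$ and $1\le h\le\sqrt L$. Let $\mathcal E$ be an event prescribing $r_\omega(N^\chi),\dots,r_{\omega^k}(N^\chi)$. Averaging over $V_k(M^\chi)\times V_k((M^\vee)^\chi)$, define
\[G(x)=\mathbf 1_{\mathcal E}(x)\cdot\EE_{\phi,\psi}\big[\mathbf 1_{(\phi,\psi)\text{ generic}}\ \ee(\langle\phi,\psi\rangle_k)\big].\]
Genericity refers here to the module $M\oplus M^\vee$.

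\begin{thm}\label{thm:CT}
On a good favored grid, $|\EE_xG(x)|\le e^{Ch^2-cL}$.
\end{thm}

\subsection{A second moment}
For $s\in A\cup B$, the decomposition group at $x_s$ acts trivially on $M[\omega]$. Let $v_s\in M[\omega]$ be the value of $\phi$ at a tame generator on which $\chi_{x_s}$ equals $\xi$. Define $w_s\in\Hom(M[\omega],\Q/\Z)$ by
\[\operatorname{inv}_{x_s}(\phi'\cup\psi)=w_s(\phi'(\Fr_{x_s}))\qquad\text{for unramified local }\phi'.\]
For fixed $x_s$, giving $w_s$ is equivalent to giving the ramification of $\psi$ there. We call $d=(v_s,w_s)_{s\in A\cup B}$ the \emph{label} of $(\phi,\psi)$. Write $G=\sum_dG_d$, where $G_d$ counts only the pairs with label $d$.

\begin{prop}\label{prop:orth}
Suppose the labels $d,d'$ differ only in the $w_s$ with $s\in B$. Suppose also that $(w_b-w_b')(v_a-v_{a'})\ne0$ for some $a,a'\in A$ and $b\in B$. Then $\EE_y\,G_d(y,z)\overline{G_{d'}(y,z')}$ is negligible, uniformly in $z$ and $z'$.
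\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:CT}, assuming Proposition \ref{prop:orth}]
Let $\Lambda$ be the number of labels, and put $g_d(y)=\EE_zG_d(y,z)$. For fixed $y$, a proportion $1/\Lambda$ of the parameters for $M\oplus M^\vee$ have a given label. So \eqref{eq:spread} gives $|g_d(y)|\le e^{Ch^2}/\Lambda$. The labels with $v_s$ constant on $A$ thus contribute at most $e^{Ch^2}\ell^{1-|A|}$.

Divide the other labels into classes by fixing everything except $(w_s)_{s\in B}$. For each class $\mathcal D$, choose $a,a'$ with $v_a\ne v_{a'}$. By Cauchy--Schwarz,
\[\Big|\EE_y\sum_{d\in\mathcal D}g_d(y)\Big|^2\le\sum_{d,d'\in\mathcal D}\EE_y\,g_d(y)\overline{g_{d'}(y)}.\]
Proposition \ref{prop:orth} applies to all but a proportion $\ell^{-|B|}$ of the pairs. The right side is therefore at most $e^{Ch^2}\ell^{-|B|}(\#\mathcal D/\Lambda)^2$ plus a negligible term. Take square roots and sum over the at most $\exp(L^C)$ classes.
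\end{proof}

\subsection{Cocycles on a free group}
We now prove Proposition \ref{prop:orth}. Choose $J\subseteq A$ of size $k+1$ containing $a$ and $a'$, and put $I=J\cup\{b\}$. Fix $z$, $z'$, and the coordinates of $y$ outside $I$. All our functions become functions on $X_I=\prod_{s\in I}X_s$.

Let $\Sigma$ be the set of primes of $F$ below $\bigcup_sX_s$. Let $\GG$ be the Galois group over $F$ of the maximal pro-$\ell$ extension of $K_1$ unramified outside $\V\cup\Sigma$. All the characters, modules and cocycles above factor through $\GG$.

Let $Y\subset\GG$ be a set of lifts of $\Gal(K_2/F)$, where $K_2$ is the maximal elementary abelian $\ell$-extension of $K_1$ unramified outside $\V$. Then $Y$ has bounded size. Together with one inertia generator $\iota_\p$ for each $\p\in\Sigma$, it generates $\GG$. Indeed, the subgroup generated surjects onto $\Gal(K_2/F)$ and contains an inertia group at every prime of $K_1$ over $\Sigma$, so Burnside's basis theorem applies over $K_1$.

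Let $\FF$ be the free profinite group on these generators, and let $\mathrm{Rel}$ be the kernel of $\FF\to\GG$. Write $\FF_E$ for the subgroup fixing a field $E$. For each $x_s\in X_s$, lying over $\p$, choose a lift $\Fr_{x_s}\in\FF$ of Frobenius. Also choose a lift
\[\tau_{x_s}=\gamma_{x_s}\,\iota_\p^{n}\,\gamma_{x_s}^{-1}\qquad(n\ge1,\ \ell\nmid n)\]
of a tame generator at $x_s$ on which $\chi_{x_s}$ equals $\xi$. Let $\alpha_{x_s}$ be the automorphism $(n\gamma_{x_s})^{-1}$ of the untwisted module $M$.

At the index $b$, we randomize these lifts. Replace $X_b$ by $X_b\times\FF_{K_1}\times\mathrm{Rel}$, with Haar measure on the last two factors. To the point $(x_b,\gamma,\gamma')$ assign the lifts $\gamma\tau_{x_b}\gamma^{-1}$ and $\gamma'\gamma\Fr_{x_b}\gamma^{-1}$, keeping $\chi_{x_b}$ and $\alpha_{x_b}$. This changes no label or average, since $\FF_{K_1}$ acts trivially on $M[\omega]$. All functions below are locally constant, so we may still treat $X_b$ as finite.

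Put $\Pi=M[\omega^{k+1}]^{Y\sqcup S}$, so that $\#\Pi\le\exp(L^C)$. For $\pi\in\Pi$, let
\[\phi_{\pi,x}\colon\FF\to M^{\chi(x)}[\omega^{k+1}]\]
be the cocycle whose values on $Y$ are given by $\pi$, whose value at $\iota_\p$ is $\alpha_{x_s}\pi_s$ if $x_s$ lies over $\p$, and which vanishes at the other $\iota_\p$. Then
\begin{equation}\label{eq:label}
\omega^k\phi_{\pi,x}(\tau_{x_s})=\omega^k\pi_s.
\end{equation}
The Galois cocycles unramified outside $\V$ and $x$ correspond bijectively to the $\pi$ for which $\phi_{\pi,x}$ vanishes on $\mathrm{Rel}$.

Given $x,x'\in X_I$ and $I'\subseteq I$, put $\Delta_{I'}f=\sum_{U\subseteq I'}(-1)^{|U|}f(x^U)$. Here $x^U$ agrees with $x'$ on $U$ and with $x$ elsewhere.

\begin{lem}\label{lem:diff}
Suppose $|I'|=k+1$. For $\gamma\in\FF$, put $\Phi_{I'}(\gamma)=\Delta_{I'}\big(x\mapsto\phi_{\pi,x}(\gamma)\big)$.
\begin{enumerate}
\item This element lies in $M[\omega]$. It depends only on $\gamma$, the pairs $(x_s,x_s')_{s\in I'}$, and the values $(\omega^k\pi_s)_{s\in I'}$, and it is linear in these values.
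\item Let $E_0$ be the extension of $K_1$ cut out by the $\chi_{x_s}$ and $\chi_{x'_s}$ with $s\in I'$. Then $\Phi_{I'}(\gamma'\gamma)=\Phi_{I'}(\gamma')+\Phi_{I'}(\gamma)$ for $\gamma'\in\FF_{E_0}$.
\item If $\p$ lies below no $x_s$ or $x'_s$ with $s\in I'$, then $\Phi_{I'}$ vanishes on the conjugates of $\iota_\p$.
\end{enumerate}
\end{lem}
\begin{proof}
By continuity we may take $\gamma$ to be a finite word. The cocycle relation writes $\phi_{\pi,x}(\gamma)$ as a sum of terms
\[\pm\chi(x)(\gamma_1)\cdot\gamma_1\phi_{\pi,x}(\iota).\]
Here $\iota$ is a generator, $\gamma_1$ is an initial segment of the word, and $\gamma_1$ acts by the untwisted action. The list of terms does not depend on $x$ or $\pi$.

Differencing a factor $\chi_{x_j}(\gamma_1)$ produces a multiple of $\omega$. So $\Delta_{I'}$ kills a term unless $\iota=\iota_\p$ with $\p$ below $X_s$ for some $s\in I'$. In that case it gives
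\[\pm\prod_{j\in I'\setminus\{s\}}\frac{\chi_{x_j}(\gamma_1)-\chi_{x_j'}(\gamma_1)}{\omega}\cdot\gamma_1\big(\mathbf 1_{x_s\mid\p}\,\alpha_{x_s}-\mathbf 1_{x_s'\mid\p}\,\alpha_{x_s'}\big)\omega^k\pi_s,\]
because the remaining characters act trivially on $M[\omega]$. This proves (1). The expression depends on $\gamma_1$ only through $\Gal(E_0/F)$, which proves (2).

The expression is also unchanged if we omit all characters and parameters indexed outside $I'$. After this omission, a generator $\iota_\p$ as in (3) acts trivially and has value zero at every vertex $x^U$. This proves (3).
\end{proof}

\subsection{Removing the lower levels}
Call a function from $X_I$ to an abelian group \emph{flat} if $\Delta_I$ kills it. Since $|I|\ge3$, any sum of functions of two coordinates is flat. So $\chi(x)(\gamma)$ is flat whenever $\gamma$ depends on at most one coordinate. The following functions are also flat.
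\begin{itemize}
\item $\phi_{\pi,x}(\gamma)$ for fixed $\gamma$. By Lemma \ref{lem:diff}(1), its $(k+1)$-fold differences do not depend on the last coordinate.
\item $\omega\phi_{\pi,x}(\gamma)$ for $\gamma$ depending on one coordinate $x_s$, since $\Delta_{I\setminus\{s\}}$ kills it. If $\omega^k\pi=0$, the same is true of $\phi_{\pi,x}(\gamma)$.
\item $\phi_{\pi,x}(\tau_{x_s})$. Writing $\tau_{x_s}=\gamma\iota_\p^n\gamma^{-1}$, this equals $\gamma\phi_{\pi,x}(\iota_\p^n)-\omega\phi_{\pi,x}(\gamma)$. For fixed $x_s$, the first term is $\prod_{j\in I\setminus\{s\}}\chi_{x_j}(\gamma)$ times a constant, so $\Delta_{I\setminus\{s\}}$ kills it.
\end{itemize}

Call a complex function \emph{simple} if it equals $\sum_ic_i\ee(f_i)$, with each $f_i$ flat and $\sum_i|c_i|\le\exp(L^C)$. Sums of $\exp(L^C)$ simple functions are simple, as are products of $L^C$ of them. If $f$ is flat with values in a finite group, then $\mathbf 1_{f=f_0}$ is an average of functions $\ee(f_i)$ with $f_i$ flat, by orthogonality of characters.

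\begin{lem}\label{lem:expand}
We can write $G_d=\sum_ic_i\ee(f_i)$ on $X_I$, where $\sum_i|c_i|\le\exp(L^C)$ and every $f_i$ satisfies
\begin{equation}\label{eq:top}
\Delta_If_i=\sum_{s\in I}w_s\big(\Phi_{I\setminus\{s\}}(\Fr_{x_s})-\Phi_{I\setminus\{s\}}(\Fr_{x'_s})\big).
\end{equation}
Here each $\Phi$ is formed with $\omega^k\pi_j=v_j$ for $j\in I$. In particular, the right side does not depend on $z$.
\end{lem}
\begin{proof}
Parameterize the cocycles valued in $(M^\vee)^\chi[\omega^k]$ by a group $\Pi'$ in the same way. For fixed $\pi\in\Pi$ and $\pi'\in\Pi'$, define the \emph{record} of $x$ to consist of the following data.
\begin{itemize}
\item The values of $\chi(x)$, $\phi_{\pi,x}$ and $\phi_{\pi',x}$ at fixed lifts of generators of the decomposition groups at $\V$ and at the $x_s$ with $s\notin I$.
\item For $s\in I$, the value $\chi(x)(\Fr_{x_s})$ and the untwisted action of $\Fr_{x_s}$ on $(M\oplus M^\vee)[\omega^{k+2}]$.
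\item For $s\in I$, the values $\phi_{\pi,x}(\tau_{x_s})$, $\omega\phi_{\pi,x}(\Fr_{x_s})$, $\phi_{\pi',x}(\tau_{x_s})$ and $\phi_{\pi',x}(\Fr_{x_s})$, and the label $w_s$ determined by $x_s$ and $\omega^{k-1}\pi'_s$.
\end{itemize}
The record is flat and takes at most $\exp(L^C)$ values, so any bounded function of it is simple. The condition that a cocycle vanishes on $\mathrm{Rel}$ is the vanishing of a flat function, so its indicator is simple too. For cocycles that vanish on $\mathrm{Rel}$, the record decides whether $\omega\phi_{\pi,x}$ and $\phi_{\pi',x}$ are Selmer. It also determines the label and genericity of $(\omega^k\phi_{\pi,x},\omega^{k-1}\phi_{\pi',x})$.

Let $\widetilde\Pi_x\subseteq\Pi$ be the subgroup of parameters giving Galois cocycles. Let $\Pi_x\subseteq\Pi[\omega^k]$ and $\Pi'_x\subseteq\Pi'$ be the subgroups giving Selmer cocycles. We have shown that $\mathbf 1_{\pi\in\Pi_x}$ is simple. Any subgroup $U$ of $\Pi$ has at most $L^C$ generators, so $\mathbf 1_{U\subseteq\Pi_x}$ is simple. There are at most $\exp(L^C)$ subgroups, and chains of them have length at most $L^C$. Iterating the identity
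\[\mathbf 1_{\Pi_x=U}=\mathbf 1_{U\subseteq\Pi_x}-\sum_{U'\supsetneq U}\mathbf 1_{\Pi_x=U'}\]
therefore shows that $\mathbf 1_{\Pi_x=U}$ is simple. The same holds for $\widetilde\Pi_x$ and $\Pi'_x$. The orders of the groups $\Pi_x[\omega^j]$ determine $r_\omega,\dots,r_{\omega^k}$, so $\mathbf 1_{\mathcal E}$ is simple.

The average defining $G_d$ may be taken over $\pi'\in\Pi'_x$ and over the $\pi\in\widetilde\Pi_x$ with $\omega\pi\in\Pi_x$, since these groups surject onto the two spaces $V_k$. Put $\widetilde\phi=\phi_{\pi,x}$. The terms of \eqref{eq:CT} at places outside $I$ depend only on the record.

For $s\in I$, choose $m'\in M$ with $\omega m'=\widetilde\phi(\tau_{x_s})$. Locally, $\omega\widetilde\phi$ is the coboundary of an element of $M$. Evaluation at $\tau_{x_s}$ shows that this element is $\omega m'$ modulo $M[\omega]$, on which the local action is trivial. So we may take $\phi'_{x_s}$ to be the coboundary of $m'$, and the local term is
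\[w_s\big(\widetilde\phi(\Fr_{x_s})-(\Fr_{x_s}-1)m'\big).\]
The element $(\Fr_{x_s}-1)m'$ depends only on the record. Extend each $w_s$ to a homomorphism $M\to\Q/\Z$. Then $G_d$ is a sum, over the $\pi$ with $\omega^k\pi_s=v_s$ for $s\in I$, of simple functions times
\[\ee\Big(\sum_{s\in I}w_s(\phi_{\pi,x}(\Fr_{x_s}))\Big).\]
Applying $\Delta_{I\setminus\{s\}}$ and then $\Delta_{\{s\}}$ to the $s$th term gives \eqref{eq:top}.
\end{proof}

\subsection{The proof of Proposition \ref{prop:orth}}
The labels $d$ and $d'$ have the same $v_s$ on $I$ and the same $w_s$ on $J$. So the terms of \eqref{eq:top} with $s\in J$ cancel in the product $G_d(y,z)\overline{G_{d'}(y,z')}$. Put $\lambda=w_b-w'_b$ and $\eta(\gamma)=\ee(\lambda\Phi_J(\gamma))$.

Applying Cauchy--Schwarz once in each coordinate gives the box inequality $|\EE\,\ee(f)|^{2^{k+2}}\le\EE\,\ee(\Delta_If)$. The mean we want is therefore at most
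\begin{equation}\label{eq:box}
\exp(L^C)\Big(\EE_{(x_s,x_s')_{s\in J}}\big|\EE_{x_b}\,\eta(\Fr_{x_b})\big|^2\Big)^{2^{-k-2}}.
\end{equation}
Outside probability $\exp(-(\log H)^{\theta/3})$, the primes $x_s$ and $x'_s$ lie over different primes of $F$ for every $s\in J$. Fix such a choice.

By Lemma \ref{lem:diff}(2), $\eta$ restricts to a character of $\FF_{E_0}$. We claim this character is nontrivial. Form an iterated commutator $\gamma$ of the $\tau_{x_s}$ with $s\in J$, starting with $[\tau_{x_a},\tau_{x_{a'}}]$. It lies in $\FF_{E_0}$, since $E_0/K_1$ is abelian.

A cocycle defines an action of $\FF$ on $M[\omega^{k+1}]$ by affine maps. At any vertex $x^U$ with $U\ne\emptyset$, some $\tau_{x_s}$ acts as the identity, so $\gamma$ does too. At the vertex $x$, each $\tau_{x_s}$ acts by $m\mapsto\xi m+m_s$, where $\omega^km_s=v_s$ by \eqref{eq:label}. The first commutator is translation by $\pm\omega(m_a-m_{a'})$. Each of the $k-1$ further commutators multiplies this by $\pm\omega$. Thus
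\[\Phi_J(\gamma)=\pm(v_a-v_{a'}),\]
and $\eta(\gamma)\ne1$ by hypothesis.

If $\eta$ is nontrivial on $\mathrm{Rel}$, the inner mean in \eqref{eq:box} is zero, by our randomization of the lifts. Otherwise $\eta$ is a function on a finite Galois $\ell$-group over $K_1$. This group can be taken to have exponent dividing $q\ell$. By Lemma \ref{lem:diff}(3), it can also be taken to be unramified outside $\V$ and the $2k+2$ chosen primes of $F$.

The average of $\eta$ over conjugates is $\sum_\rho c_\rho\rho$, where $\rho$ runs over irreducible characters and $|c_\rho|\le1$. Since $\eta(\gamma'\gamma)=\eta(\gamma')\eta(\gamma)$ for $\gamma'\in\FF_{E_0}$, only constituents of $\operatorname{Ind}_{E_0}^{K_1}\eta$ occur. None of these is trivial. Their number and their degrees are at most $[E_0:K_1]\le q^{2k+2}$.

Irreducible representations of $\ell$-groups are monomial. So each $\rho$ is induced from a nontrivial linear character over a field $E$ with $[E:K_1]\le q^{2k+2}$. This character cuts out an extension $E'/E$ of degree at most $q\ell$. By \eqref{eq:k}, Lemma \ref{lem:cheb} applies to $E'/E$ with $\beta=\theta$.

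Let $Z\ge Z(10\theta)$ be the right endpoint of the $b$th interval. The sum of $\rho$ over the primes of $K_1$ in this interval equals the sum of the linear character over the primes of $E$, up to $Z^{1/2}(\log H)^{O(1)}$ from primes of higher degree. It is therefore at most $Z\exp(-(\log H)^\theta)(\log H)^{O(1)}$. The original set $X_b$ has $\gg Z\log\alpha/\log Z$ elements. So the inner mean in \eqref{eq:box} is at most $\exp(-(\log H)^{\theta/2})$.

Since $2^{k+2}\le(\log H)^{\theta/8}$, the expression \eqref{eq:box} is negligible. \qed

\section{Finding the distribution of Selmer ranks}\label{sec:final}

\subsection{The upper bounds}
By Proposition \ref{prop:good}, both upper bounds in Theorem \ref{thm:main} follow from the next result.

\begin{thm}\label{thm:grid}
On a good favored grid, $\sum_{\mathbf r}|\Pr(\mathbf r(N^{\chi(x)})=\mathbf r)-P_N(\mathbf r)|\ll e^{-ct}$.
\end{thm}
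\begin{proof}
We may assume $t$ is large. Put $R=\epsilon\sqrt t$ with $\epsilon$ small, and put $k_0=\lfloor\epsilon_0t\rfloor$. By Proposition \ref{prop:base}, the event $r_\omega>R$ has probability $O(e^{-ct})$ under both distributions.

Let $\mathcal E$ prescribe the first $k\le k_0$ ranks to be $R\ge r_1\ge\dots\ge r_k$. Modulo torsion classes, the $k$th pairing for $N$ is given by an $(r_k-u)\times r_k$ matrix or, by Lemma \ref{lem:parity}, an alternating $r_k\times r_k$ matrix. Expand the indicator that its kernel has dimension $j$ in characters of this space of matrices. The constant term is $P(j\,|\,r_k)$.

Every other character has the form $\ee(\sum_{i\le h}\langle\phi_i,\psi_i\rangle_k)$ with $1\le h\le R$. Here the $\phi_i$ are independent and so are the $\psi_i$. In the alternating case, all $2h$ classes are independent. By invariance under change of basis, the coefficient of the character depends only on $h$.

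Independent tuples make up at least $1/16$ of all tuples. By Lemma \ref{lem:regular}, they are exactly the generic tuples, outside a set of $x$ of probability at most $e^{Ch^2-ct}$. So Theorem \ref{thm:CT} gives
\[\big|\Pr(\mathcal E\text{ and }r_{\omega^{k+1}}=j)-\Pr(\mathcal E)P(j\,|\,r_k)\big|\le e^{CR^2-ct},\]
with $c$ and $C$ independent of $\epsilon$. There are at most $(k_0+2)^{R+2}=e^{o(t)}$ choices of $(k,\mathcal E,j)$. Starting from Proposition \ref{prop:base} and summing these errors, we get the claimed bound for the first $k_0$ ranks.

The absorbing states of the predicted chain are $\max(u,0)$ in the non-self-dual case, and $0$ and $1$ in the alternating case. From any state, the chain is absorbed in one step with probability at least $1/4$. So, outside probability $O(e^{-ct})$, both sequences reach an absorbing state by step $k_0$. The actual sequence is constant from then on, since its later pairings vanish for reasons of dimension.
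\end{proof}

\subsection{The lower bound for critical modules}
We show that twists at the boundary of the favored set are common, and that they have too many Selmer elements.

\begin{lem}\label{lem:boundary}
Suppose $N$ is critical. There is a constant $C_2$ such that a proportion $\gg L^{-1/2}$ of the favored twists in $\mathbb X(H)$ come from good grids with $t\le C_2$.
\end{lem}
\begin{proof}
Work on a piece of the family that has positive density. Choose $T$ with $f_T$ nonzero and of mean zero. By \eqref{eq:HR} with $z=\exp(\pm f_T/\sqrt L)$ on the tiny primes, these primes contribute $O(\sqrt L)$ to $\sum_sf_T(\sigma_s)$ with probability as close to $1$ as we like.

Condition on the cell, on $\chi_0$, and on the types of the tiny indices. Up to a negligible error, the numbers of other indices of each type form a uniform multinomial vector with $\asymp L$ trials. With overall probability $\gg1$, the grid is favored, this vector is within $O(\sqrt L)$ of its mean, and $\sum_sf_T(\sigma_s)=O(\sqrt L)$.

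Choose $\sigma,\sigma'$ with $f_T(\sigma')<f_T(\sigma)$. Replacing $q$ indices of type $(\sigma,1)$ by indices of type $(\sigma',1)$ preserves the restrictions at $\V$ and lowers $\sum_sf_T(\sigma_s)$. After $O(\sqrt L)$ such steps, the vector is no longer favored. The vector just before the first exit has $t\le C_2$.

Each of these endpoints arises from $O(\sqrt L)$ starting vectors. By Stirling's formula, all vectors within $O(\sqrt L)$ of the mean have comparable probabilities. So the endpoints have total probability $\gg L^{-1/2}$. Removing the grids that are not good costs $O(e^{-cL})$.
\end{proof}

\begin{lem}\label{lem:excess}
On a good favored grid, $\sum_j\ell^j\nu_X(j)\ge c\,\mathbf 1_{t\le C_2}-O(e^{-cL})$.
\end{lem}
\begin{proof}
Fix $y$ and take $M=N$. By Theorem \ref{thm:smith}(d), the Selmer elements with $Q(m)$ equal to $0$ or $N[\omega]$ already supply the predicted first moment, up to $O(e^{-cL})$. Suppose $t\le C_2$, so that $\mathcal T(T)\gg1$ for some $T\ne0,N[\omega]$. It suffices to show that the expected number of Selmer elements with $Q(m)=T$ is $\gg1$.

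Let $T_s$ be the group of $n\in T^{\sigma_s}$ for which $\delta_{\sigma_s}(n)$ lies in the image of $T$. The sequence $0\to N[\omega]/T\to(N/T)[\omega]\to T\to0$ gives
\[\#T_s\cdot\#(T^\perp)^{\sigma_s}=\#(N/T)[\omega]^{\sigma_s}.\]
Let $W$ be the space of $m\in\MM_0$ with $\phi_0=0$ and $n_s\in T_s$ for all $s$. It has bounded index in $\bigoplus_sT_s$. We have $T_s=T$ when $\sigma_s=1$. So, outside a proportion $O(e^{-cL})$ of $W$, each element of $T$ occurs as $n_s$ for at least three $s\in S_{\rm lg}$. These $m$ are not borderline and have $Q(m)=T$.

For such $m$, let $U(m)$ be the group of $r\in\RR$ for which $r_s|_T$ is a single affine function of $n_s$. It contains $\bigoplus_s(T^\perp)^{\sigma_s}$. By Theorem \ref{thm:smith}(b), it contains every unignorable $r$. So, up to a negligible error, \eqref{eq:fourier} gives
\[\Pr(m\text{ is Selmer})=\frac{\#U(m)}{\#\RR}\Pr\big(\langle U(m),m\rangle_x=0\big).\]

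For fixed $x$, lift the maps $a_{s,x}$ to linear maps $\widetilde a_s\colon W\to T$. Then $\langle U(m),m\rangle_x=0$ whenever
\[\sum_s\gamma_s\widetilde a_s(m)=0\qquad\text{and}\qquad\sum_s\gamma_s\,n_s\otimes\widetilde a_s(m)=0.\]
These are boundedly many equations of degree at most $2$, and $m=0$ is a solution. By Warning's second theorem, a proportion $\gg1$ of $W$ satisfies them. The expected number we want is therefore
\[\gg\prod_s\frac{\#T_s\cdot\#(T^\perp)^{\sigma_s}}{\#N[\omega]^{\sigma_s}}=\mathcal T(T)\gg1.\qedhere\]
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Let $\nu$ be the mean of $\nu_X$ over the good favored grids. The last two lemmas give $\sum_j\ell^j\nu(j)\gg L^{-1/2}$. By Cauchy--Schwarz and Proposition \ref{prop:base},
\[\sum_{j>R}\ell^j|\nu_X(j)|\le\ell^{-R}\Big(\sum_j|\nu_X(j)|\Big)^{1/2}\Big(\sum_j\ell^{4j}|\nu_X(j)|\Big)^{1/2}\ll\ell^{-R}e^{-ct}.\]
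By Proposition \ref{prop:good}, the mean of this is $O(\ell^{-R}L^{-1/2})$. Taking $R$ to be a large constant gives $\sum_{j\le R}|\nu(j)|\gg L^{-1/2}$. The twists outside good grids change this by $O(e^{-cL})$, so $D(H)\gg L^{-1/2}$.
\end{proof}

\subsection{Several modules}
\begin{proof}[Proof of Theorem \ref{thm:joint}]
Choose $(K/F,\V)$ for all the modules together. By Proposition \ref{prop:good} and its proof, it suffices to consider good grids on which $t\ge cL$ for every $N_i$. The modules $N_i$, together with the duals of the non-self-dual ones, are pairwise unrelated. Since they are noncritical, \cite[Proposition 4.7]{Smi2} applies to them with the constant function as common superlative. So Lemma \ref{lem:regular} holds for their direct sums, with the same proof.

We first show that the joint moments factor. Take $M=\bigoplus_iM_i$ with $M_i=N_i^{\oplus h_i}$, of corank $g\le L$. We need only count nonborderline Selmer elements with $Q(m)$ cofavored. After a change of basis, such a $Q(m)$ is the $\omega$-torsion of a sum of some of the summands, and the remaining components of $m$ are arbitrary torsion classes. It therefore suffices to show that the expected number of generic Selmer elements for $M$ is the product of those for the $M_i$, up to $e^{Cg^2-cL}$.

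All but a proportion $e^{Cg-cL}$ of $\MM_0$ is generic. Indeed, it suffices that the $n_s$ affinely span $M[\omega]$ on each of three disjoint sets of large indices with $\sigma_s=1$. For generic $m$, the sum \eqref{eq:fourier} reduces to a sum over the pairs $(\Gamma,r_0)$ of \eqref{eq:unign}. Since $\Gamma$ is alternating, \cite[Proposition 5.4]{Smi2} shows that $\langle r,m\rangle_x$ does not depend on $z$. So, within the allowed error, the expected number is
\[\frac1{\#\RR}\sum_{\Gamma,r_0}\ \sum_{m\in\MM_0}\ee\big(\langle(\Gamma n_s+r_0)_s,m\rangle_x\big).\]
The $\Gamma$ that are block diagonal for $\bigoplus_iM_i$ give exactly the product of the corresponding sums for the $M_i$.

A nonzero map $N_i[\omega]\to N_j^\vee[\omega]$ commuting with the connecting maps is an isomorphism \cite[Remark 4.6]{Smi2}. Hence no other $\Gamma$ commutes with the connecting maps. By Theorem \ref{thm:smith}(c), its inner sum splits into quadratic Gauss sums of rank at least $cL-Cg$. It is thus at most $e^{Cg-cL}\#\RR$, and the moments factor.

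This gives the joint version of \eqref{eq:moments}. Apply it to products of the polynomials $p_j$, one for each module, with $h=\lfloor\epsilon\sqrt L\rfloor$. By \eqref{eq:interp}, each error term has expectation at most $\ell^{-h^2/4+O(h)}$. So the ranks $r_\omega(N_i^\chi)$ follow the product law up to $O(e^{-cL})$.

For the higher ranks, a nontrivial character of the product of the matrix spaces is given by the pairing for some nonzero $M=\bigoplus_iN_i^{\oplus h_i}$. Section \ref{sec:CT} used only \eqref{eq:sha} and \eqref{eq:spread} about $M$, and only the simplicity of $\mathbf 1_{\mathcal E}$ about $\mathcal E$. The indicator of a joint event is a product of $n$ simple functions, so Theorem \ref{thm:CT} holds here as well. The induction in Theorem \ref{thm:grid}, applied to the product chain, completes the proof.
\end{proof}

\end{document}
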